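\documentclass{amsart}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathbb X}
\newcommand{\Sch}{\mathcal S}
\newcommand{\SD}{\mathfrak S}
\newcommand{\T}{\mathcal T}
\newcommand{\Rb}{\overline{\mathbb R}}

\begin{document}

\title[The elliptic-hyperbolic Ishimori system]
{The Cauchy problem of the elliptic-hyperbolic Ishimori system with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
We solve the direct and inverse scattering problems of the integrable elliptic-hyperbolic Ishimori system for Schwartz data of any size and any degree. As a consequence, generic data give global smooth solutions, while some data blow up in finite time with an explicit self-similar profile.

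\tableofcontents

\section{Introduction}

The elliptic-hyperbolic Ishimori system (or the Ishimori-I equation)
\begin{equation}\label{E:Ish}
S_t=S\times\Delta S+\phi_xS_x-\phi_yS_y,\qquad
\phi_{xy}=\rho:=S\cdot(S_x\times S_y),
\end{equation}
for a map $S(x,y,t)$ into the unit sphere $\mathbb S^2\subset\R^3$, is an integrable extension of the Heisenberg spin chain to two space dimensions \cite{I}, \cite{KM}. It couples the Schr\"odinger map equation to a wave equation, written here in characteristic coordinates. The Dirichlet energy $\int|\nabla S|^2$ is invariant under the scaling of the system, but it is not conserved. We fix the potential by the radiation condition
\begin{equation}\label{E:rad}
\phi(x,y,t)=\int_{-\infty}^x\int_{-\infty}^y\rho(x',y',t)\,dy'dx'.
\end{equation}
Identify $S$ with the Hermitian matrix
$\left(\begin{smallmatrix}S_3&S_1-iS_2\\ S_1+iS_2&-S_3\end{smallmatrix}\right)$,
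so that the north pole is $\sigma=\mathrm{diag}(1,-1)$. With $\partial_\pm=\partial_x\pm\partial_y$, the system has the Lax pair
\begin{gather}
L=\partial_--S\partial_+,\qquad M=\partial_t+iS\partial_+^2-B\partial_+,\label{E:Lax}\\
B=-\tfrac i2\left(S\partial_-S+\partial_+S\right)+\tfrac v2(1+S)+\tfrac w2(1-S),\label{E:B}
\end{gather}
where $v=\phi_x$ and $w=-\phi_y$.

Most of the analysis of the Ishimori system concerns its other version, in which the dispersion is hyperbolic and $\phi$ solves a Poisson equation \cite{So}, \cite{Su}, \cite{KPV}, \cite{KN}. In (\ref{E:Ish}) the coefficients $\phi_x,\phi_y$ do not decay in all directions, and they cause a loss of derivatives. Global solutions were obtained by Hayashi and Saut \cite{HS} for small analytic data; see also \cite{HN}. On the integrable side, Konopelchenko and Matkarimov \cite{KM} formulated an inverse spectral transform, and Dubrovsky and Konopelchenko \cite{DK} used degenerate kernels to produce localized solutions. To our knowledge it has remained open whether smooth, rapidly decaying data of large size give global solutions.

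In this paper we answer that question: generic data do, but not all data do. We work in the space
\[
\X=\{S:\R^2\to\mathbb S^2\ |\ S-\sigma\in\Sch(\R^2)\},
\]
with the topology of the Schwartz space $\Sch$. It contains maps of every degree. The scattering data of $S\in\X$ will be one complex function $\Phi\in\Sch(\R^2)$, and the inverse problem will be the linear system
\begin{equation}\label{E:GL}
\begin{split}
\alpha(s)+\int_{-\infty}^y\Phi(s,r)\beta'(r)\,dr&=c_2\Phi(s,y),\\
\beta(r)-\int_{-\infty}^x\overline{\Phi(s,r)}\,\alpha'(s)\,ds&=-c_1\overline{\Phi(x,r)}
\end{split}
\end{equation}
for $\alpha,\beta\in H^1(\R)$. Here $c\in\C^2$, and $z=(x,y)$ lies in the compact square $\Rb^2=[-\infty,\infty]^2$. The system is Fredholm of index zero.

\begin{definition}\label{D:SD}
A point $z\in\Rb^2$ is regular for $\Phi$ if (\ref{E:GL}) with $c=0$ has only the zero solution, and singular otherwise. At a regular point we define the $2\times2$ matrices $U_\Phi$, $S_\Phi$ by
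\[
U_\Phi(z)c=c-\binom{\alpha(x)}{\beta(y)},\qquad S_\Phi=U_\Phi\sigma U_\Phi^*.
\]
We let $\SD$ be the set of $\Phi\in\Sch(\R^2)$ that have no singular point in $\Rb^2$.
\end{definition}

\begin{theorem}\label{T:IST}
The set $\SD$ is open in $\Sch(\R^2)$, and $\Phi\mapsto S_\Phi$ is a homeomorphism of $\SD$ onto $\X$.
\end{theorem}

The inverse map $\T:\X\to\SD$ is the scattering transformation. We build it from eigenfunctions attached to characteristic half planes, as in the scattering theory of the hyperbolic Dirac system \cite{N}, \cite{FS}. Only Volterra equations occur, so no smallness is needed. The derivatives in (\ref{E:GL}) are a Hermitian form of Zakharov's differential reduction for orthogonal nets \cite{Z}. For degenerate kernels our formulas are a Hermitian form of the vectorial Ribaucour transformation \cite{LM}.

By a solution on a time interval $I$ we mean a map $S:I\to\X$, with $S-\sigma\in C^1(I;\Sch)$, which satisfies (\ref{E:Ish}) and (\ref{E:rad}).

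\begin{theorem}\label{T:cauchy}
Let $S_0\in\X$ and $\Phi(t)=e^{-it\Delta}\T(S_0)$. There is a unique maximal solution with $S(0)=S_0$. It is $S(t)=S_{\Phi(t)}$, and its interval of existence is the component of $0$ in the open set $\{t\,|\,\Phi(t)\in\SD\}$.
\end{theorem}

Thus global existence is decided by the solvability of (\ref{E:GL}) along a linear flow. The main results are the next two theorems.

\begin{theorem}\label{T:generic}
The data $S_0$ whose solution exists for all $t\in\R$ form a dense $G_\delta$ subset of $\X$.
\end{theorem}

The Fredholm determinant of (\ref{E:GL}) is a complex function of three real variables, so one might expect it to vanish stably along curves. It does not, because the reality of $S$ gives a positivity identity for (\ref{E:GL}). This identity forces every null vector to satisfy the two further complex conditions $\alpha(x)=\beta(y)=0$. After approximating $\Phi$ by a degenerate kernel, we are left with a finite linear system and a dimension count.

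The same identity tells us where to look for singularities.

\begin{theorem}\label{T:blowup}
For $m>1$, let $\Sigma_m:\R^2\to\mathbb S^2$ be the map whose stereographic coordinate $(S_1+iS_2)/(1+S_3)$ is
\begin{equation}\label{E:profile}
\frac{2mXY}{m^2X^2-Y^2+2i(m^2-1)}.
\end{equation}
There are $S_0\in\X$ and $T\in(0,\infty)$ such that the solution exists exactly on $(-\infty,T)$ and
\[
S\big(X\sqrt{T-t},\,Y\sqrt{T-t},\,t\big)\to\Sigma_m(X,Y)\quad\text{in }C^\infty_{loc}(\R^2)\text{ as }t\uparrow T.
\]
Moreover, $\liminf_{t\uparrow T}\sqrt{T-t}\,\|\nabla S(t)\|_{L^\infty}>0$ and $\|\nabla S(t)\|_{L^2}\to\infty$ as $t\uparrow T$.
\end{theorem}

This differs from the known blow-up of Schr\"odinger maps \cite{MRR}, \cite{P}, where a harmonic map concentrates faster than the self-similar rate and the energy stays bounded. Closer precedents are the exact singular solutions of Ozawa \cite{O} for the Davey--Stewartson II equation and of Taimanov \cite{Ta} for the modified Novikov--Veselov equation. Our results concern the integrable coupling and the boundary condition (\ref{E:rad}) only.

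Sections \ref{S:eigen} and \ref{S:data} treat the direct problem. Section \ref{S:inv} treats the inverse problem and completes the proof of Theorem \ref{T:IST}. Theorems \ref{T:cauchy}, \ref{T:generic} and \ref{T:blowup} are proved in Sections \ref{S:cauchy}, \ref{S:generic} and \ref{S:blowup}.

\section{Direct problem I: Eigenfunctions}\label{S:eigen}

Fix $S\in\X$. We write $\epsilon_1,\epsilon_2$ for the standard basis of $\C^2$ and $\psi^1,\psi^2$ for the components of a vector. The edges $y=-\infty$, $y=+\infty$, $x=-\infty$, $x=+\infty$ of $\Rb^2$ are called bottom, top, left and right.

Define $e_1,e_2:\R^2\to\C^2$ by
\[
\partial_ye_1=\tfrac12S_ySe_1,\quad e_1(x,-\infty)=\epsilon_1,\qquad
\partial_xe_2=\tfrac12S_xSe_2,\quad e_2(-\infty,y)=\epsilon_2.
\]
Since $S^2=1$, the first derivatives of $S$ anticommute with $S$. Hence the coefficients above are skew-Hermitian, and $Se_j$ solves the same equation as $e_j$. It follows that $Se_1=e_1$, $Se_2=-e_2$, and $U=(e_1,e_2)$ is unitary with $S=U\sigma U^*$. All derivatives of $U$ are bounded. Its off-diagonal entries are in $\Sch$, because $[U,\sigma]=(S-\sigma)U$. Finally,
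\begin{equation}\label{E:pq}
\partial_ye_1=p\,e_2,\qquad\partial_xe_2=q\,e_1,\qquad\text{with }p,q\in\Sch(\R^2).
\end{equation}

The equation $L\psi=0$ reads $(1-S)\psi_x=(1+S)\psi_y$, and then both sides must vanish. So it is equivalent to
\begin{equation}\label{E:chi}
\psi_x=\chi_1e_1,\qquad\psi_y=\chi_2e_2
\end{equation}
for scalar functions $\chi_1,\chi_2$. By (\ref{E:pq}), the compatibility condition for (\ref{E:chi}) is $\partial_y\chi_1=q\chi_2$, $\partial_x\chi_2=p\chi_1$.

\begin{lemma}\label{L:goursat}
Let $(x_0,y_0)\in\Rb^2$ and $a,b\in\Sch(\R)$. The system
\begin{equation}\label{E:volt}
\chi_1=a(x)+\int_{y_0}^y(q\chi_2)(x,y')\,dy',\qquad
\chi_2=b(y)+\int_{x_0}^x(p\chi_1)(x',y)\,dx'
\end{equation}
has a unique bounded continuous solution. Uniqueness also holds on any rectangle with a corner at $(x_0,y_0)$. The solution is smooth, and for all $N$ and all multi-indices $\gamma$,
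\begin{equation}\label{E:decay}
\langle x\rangle^N|\partial^\gamma\chi_1|+\langle y\rangle^N|\partial^\gamma\chi_2|\le C_{N,\gamma}.
\end{equation}
Here $C_{N,\gamma}$ is bounded by a Schwartz seminorm of $(a,b)$, uniformly in $(x_0,y_0)$. In the seminorms (\ref{E:decay}) the solution depends continuously on $(p,q,a,b)$, and it is $C^1$ in any parameter in which these are $C^1$.
\end{lemma}

\begin{proof}
We have $|p|,|q|\le C\langle x\rangle^{-2}\langle y\rangle^{-2}$. So the $2n$-th power of the integral operator in (\ref{E:volt}) has norm at most $C^n/(n!)^2$ on bounded functions, on the plane or on a rectangle as above. This gives existence and uniqueness.

We prove (\ref{E:decay}) by induction on $|\gamma|$. For $\gamma=0$ it follows from (\ref{E:volt}). A derivative of $\chi_1$ containing $\partial_y$ is a derivative of $q\chi_2$ of lower order. The remaining derivative is
\[
\partial_x^k\chi_1=a^{(k)}+\int_{y_0}^y\partial_x^k(q\chi_2)\,dy',
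\]
and $\partial_x^j\chi_2=\partial_x^{j-1}(p\chi_1)$ involves only lower order derivatives for $1\le j\le k$. The argument for $\chi_2$ is symmetric. Differences and difference quotients of solutions satisfy (\ref{E:volt}) with an inhomogeneous term, and the same estimates give the last assertion.
\end{proof}

We call a solution $\psi$ of (\ref{E:chi}), with $\chi$ as in Lemma \ref{L:goursat}, an eigenfunction. It extends continuously to $\Rb^2$ together with its derivatives. Since $U$ is diagonal on the edges, $\psi^1$ is constant on the left and right edges. Moreover, $\chi_1=\partial_x\psi^1$ on the bottom edge and $\chi_2=\partial_y\psi^2$ on the left edge.

We need two families of eigenfunctions. For $r\in\R$, take $(x_0,y_0)=(-\infty,r)$, $a=q(\cdot,r)$ and $b=0$. By (\ref{E:pq}) we obtain an eigenfunction $\Psi(x,y;r)$ with
\begin{equation}\label{E:Psi}
\Psi(x,r;r)=e_2(x,r),\qquad\Psi(-\infty,y;r)=\epsilon_2.
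\end{equation}
For $s\in\R$, take $(x_0,y_0)=(s,-\infty)$, $a=0$ and $b=p(s,\cdot)$. We obtain $\widetilde\Psi(x,y;s)$ with
\begin{equation}\label{E:Psit}
\widetilde\Psi(s,y;s)=e_1(s,y),\qquad\widetilde\Psi(x,-\infty;s)=\epsilon_1.
\end{equation}

\section{Direct problem II: Scattering data}\label{S:data}

\begin{definition}\label{D:T}
The scattering data $\Phi=\T(S)$ of $S\in\X$ are
\[
\Phi(s,r)=-\Psi^1(s,-\infty;r).
\]
\end{definition}

\begin{lemma}\label{L:Phi}
The map $\T:\X\to\Sch(\R^2)$ is continuous, and it takes $C^1$ curves to $C^1$ curves. Moreover,
\begin{equation}\label{E:sym}
\widetilde\Psi^2(-\infty,r;s)=\overline{\Phi(s,r)}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose $\chi$ solves (\ref{E:volt}) with $(x_0,y_0)=(-\infty,r)$, $b=0$ and $a=a(x,r)\in\Sch(\R^2)$. Then $\partial_r\chi$ solves the same problem with $a$ replaced by
\[
\partial_ra(x,r)-q(x,r)\chi_2(x,r;r).
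\]
This is again in $\Sch(\R^2)$, since $\chi_2(x,r;r)=\int_{-\infty}^x(pa)(x',r)\,dx'$. By induction and Lemma \ref{L:goursat}, $\partial_s\Phi=-\chi_1(s,-\infty;r)$ belongs to $\Sch(\R^2)$. Now $\Psi^1$ is constant on the left and right edges, and it vanishes there at $y=r$ by (\ref{E:Psi}). Thus $\Phi(\pm\infty,r)=0$, and $\Phi\in\Sch(\R^2)$. The dependence on $S$ follows from the last assertion of Lemma \ref{L:goursat}.

Because $e_1\perp e_2$, the form $\widetilde\Psi(\cdot\,;s)^*d\Psi(\cdot\,;r)$ is closed. Integrate it counterclockwise around $[-\infty,s]\times[-\infty,r]$. The bottom side contributes $-\Phi(s,r)$. The left side contributes nothing since $\Psi$ is constant there, and the right side contributes nothing since $e_1^*\Psi_y=0$. On the top side $\Psi=e_2$ and $\widetilde\Psi_x\perp e_2$, so the form is $d(\widetilde\Psi^*e_2)$. This side therefore contributes the conjugate of $\widetilde\Psi^2(-\infty,r;s)$, which proves (\ref{E:sym}).
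\end{proof}

Write the left side of (\ref{E:GL}) as $(1+K_z)(\alpha,\beta)$. For any $\Phi\in\Sch(\R^2)$, the operator $K_z$ maps $H^1(\R)^2$ continuously into $\Sch(\R)^2$. Hence it is compact on each $H^k(\R)^2$, $k\ge1$, and all solutions of (\ref{E:GL}) are Schwartz functions. On the left and bottom edges the system is triangular, so those points are always regular.

\begin{lemma}\label{L:recon}
If $\Phi=\T(S)$, then $\Phi\in\SD$, $U_\Phi=U$ and $S_\Phi=S$.
\end{lemma}

\begin{proof}
Let $(\alpha,\beta)$ solve (\ref{E:GL}) at $z=(x,y)$, where $x,y>-\infty$. If $z\notin\R^2$ we take $c=0$. On the rectangle $R=[-\infty,x]\times[-\infty,y]$ put
\begin{align*}
\psi(x',y')&=c_2\Psi(x',y';y)-\int_{y'}^y\Psi(x',y';r)\beta'(r)\,dr,\\
\widetilde\psi(x',y')&=c_1\widetilde\Psi(x',y';x)-\int_{x'}^x\widetilde\Psi(x',y';s)\alpha'(s)\,ds.
\end{align*}
By (\ref{E:Psi}) and (\ref{E:Psit}), both functions satisfy (\ref{E:chi}) with bounded $\chi$. By Definition \ref{D:T}, (\ref{E:sym}) and (\ref{E:GL}), their boundary values are
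\begin{equation}\label{E:edges}
\begin{array}{lll}
\psi^1=-\alpha(x'),&\widetilde\psi^1=c_1-\alpha(x)+\alpha(x')&\text{on the bottom side},\\[2pt]
\widetilde\psi^2=-\beta(y'),&\psi^2=c_2-\beta(y)+\beta(y')&\text{on the left side}.
\end{array}
\end{equation}
So the sum $\psi+\widetilde\psi$ has $\chi_1=0$ on the bottom side and $\chi_2=0$ on the left side. By the uniqueness in Lemma \ref{L:goursat} it is constant on $R$. Comparing (\ref{E:edges}) with the value at $z$, we find
\begin{equation}\label{E:Uc}
\psi+\widetilde\psi\equiv c-\binom{\alpha(x)}{\beta(y)}=c_1e_1(z)+c_2e_2(z).
\end{equation}

Suppose $c=0$. Then $\psi$ vanishes on the top side of $R$, $\widetilde\psi$ vanishes on the right side, and $\psi=-\widetilde\psi$. Uniqueness from the corner $z$ gives $\psi=\widetilde\psi=0$. By (\ref{E:edges}), $\alpha=0$ on $(-\infty,x)$ and $\beta=0$ on $(-\infty,y)$, and then (\ref{E:GL}) gives $\alpha=\beta=0$. Thus every point is regular. By the Fredholm alternative (\ref{E:GL}) is solvable for all $c$, and (\ref{E:Uc}) says that $U_\Phi=U$.
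\end{proof}

\section{Inverse problem: Positivity and degenerate kernels}\label{S:inv}

We now start from an arbitrary $\Phi\in\Sch(\R^2)$.

\begin{lemma}\label{L:pos}
At a regular point, $U_\Phi$ is unitary. At any $z\in\Rb^2$, a solution of (\ref{E:GL}) with $c=0$ satisfies
\begin{equation}\label{E:null}
\alpha(x)=\beta(y)=0,\qquad
\int_{-\infty}^x\overline{\alpha'}\,\alpha\,ds+\int_{-\infty}^y\overline\beta\,\beta'\,dr=0.
\end{equation}
\end{lemma}

\begin{proof}
Multiply the first equation of (\ref{E:GL}) by $\overline{\alpha'}$ and integrate over $s<x$. Multiply the conjugate of the second by $\beta'$ and integrate over $r<y$. In the sum the double integrals cancel:
\[
\int_{-\infty}^x\overline{\alpha'}\alpha+\int_{-\infty}^y\overline\beta\beta'
=c_2\int_{-\infty}^x\Phi(s,y)\overline{\alpha'}\,ds-\overline{c_1}\int_{-\infty}^y\Phi(x,r)\beta'\,dr.
\]
By (\ref{E:GL}) at $r=y$ and $s=x$, the two integrals on the right equal $\overline{\beta(y)}+\overline{c_1}\Phi(x,y)$ and $c_2\Phi(x,y)-\alpha(x)$. Hence the right side is $c_2\overline{\beta(y)}+\overline{c_1}\alpha(x)$. Taking real parts gives
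\[
|\alpha(x)|^2+|\beta(y)|^2=2\,\mathrm{Re}\big(\overline{c_1}\alpha(x)+\overline{c_2}\beta(y)\big).
\]
This says that $|U_\Phi c|=|c|$. For $c=0$ the two identities give (\ref{E:null}).
\end{proof}

\begin{lemma}\label{L:SPhi}
The set $\SD$ is open. The map $\Phi\mapsto S_\Phi$ is continuous from $\SD$ to $\X$ and takes $C^1$ curves to $C^1$ curves. For $\Phi\in\SD$ we have, with all derivatives,
\begin{equation}\label{E:Ulim}
U_\Phi\epsilon_1\to\epsilon_1\ \text{ as }y\to-\infty,\qquad
U_\Phi\epsilon_2\to\epsilon_2\ \text{ as }x\to-\infty.
\end{equation}
\end{lemma}

\begin{proof}
On each $H^k(\R)^2$, the operator $K_z$ is real linear in $\Phi$ and norm continuous in $(z,\Phi)\in\Rb^2\times\Sch$. As $\Rb^2$ is compact, $\SD$ is open, and $(1+K_z)^{-1}$ is bounded uniformly in $z$ and locally uniformly in $\Phi\in\SD$. On $H^{k+2}(\R)^2$, $K_z$ has $k$ bounded continuous derivatives in $z$.

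Take $c=\epsilon_1$. The right side of (\ref{E:GL}) and its $z$-derivatives are $O(\langle x\rangle^{-N})$ in $\Sch(\R)$ for every $N$. So the same holds for $(\alpha,\beta)$, first in each $H^k$ and then, by (\ref{E:GL}), in $\Sch(\R)$. Therefore the off-diagonal entry $-\beta(y)$ of $U_\Phi$ is in $\Sch(\R^2)$. Also, $\alpha(x)=-\int_{-\infty}^y\Phi(x,r)\beta'\,dr$ tends to $0$ with its derivatives as $y\to-\infty$. The case $c=\epsilon_2$ is symmetric. This proves (\ref{E:Ulim}) and shows that $S_\Phi-\sigma=[U_\Phi,\sigma]U_\Phi^*\in\Sch$. The resolvent identity and the same bounds give the dependence on $\Phi$.
\end{proof}

We call $\Phi$ degenerate if $\Phi(s,r)=g(s)^*h(r)$ with $g,h\in\Sch(\R;\C^k)$. Such kernels are dense in $\Sch(\R^2)$. For them we set
\begin{gather*}
A_1(x)=\int_{-\infty}^xg\,(g')^*ds,\qquad A_2(y)=\int_{-\infty}^yh\,(h')^*dr,\\
G=\begin{pmatrix}g(x)&0\\0&h(y)\end{pmatrix},\qquad
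\Omega=\begin{pmatrix}A_1(x)&-1\\1&A_2(y)\end{pmatrix}.
\end{gather*}
The substitution $\alpha=g^*\zeta_1$, $\beta=h^*\zeta_2$ is a bijection between the solutions of $\Omega\zeta=Gc$ and those of (\ref{E:GL}). So $z$ is regular exactly when $\Omega$ is invertible, and then
\begin{equation}\label{E:Ufin}
U_\Phi=1-G^*\Omega^{-1}G.
\end{equation}

In the following computations we write $U=U_\Phi$, and a dot stands for $\partial_+$. We have $\partial_-G=\dot G\sigma$, $\dot\Omega=G\dot G^*$ and $\partial_-\Omega=G\sigma\dot G^*$. With $W=G^*\Omega^{-1}\dot G$ and $Z=\dot G^*\Omega^{-1}G$, it follows that
\begin{equation}\label{E:dU}
\dot U=-UZ-W,\qquad\partial_-U=-U\sigma Z-W\sigma.
\end{equation}
Let $f=(f_1(x),f_2(y))^T$ with $f_1',f_2'\in\Sch(\R)$, and let $\omega_0\in\C^{2k}$. Put
\begin{equation}\label{E:dress}
\omega=\omega_0+\binom{\int_{-\infty}^xgf_1'\,ds}{\int_{-\infty}^yhf_2'\,dr},\qquad
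\theta=\Omega^{-1}\omega,\qquad
\eta_j=\partial_+^jf-(\partial_+^jG)^*\theta,
\end{equation}
and $\psi=\eta_0$. Then $\dot\theta=\Omega^{-1}G\eta_1$ and $\partial_-\theta=\Omega^{-1}G\sigma\eta_1$. Hence
\begin{equation}\label{E:dpsi}
\dot\psi=U\eta_1,\qquad\partial_-\psi=U\sigma\eta_1,\qquad\dot\eta_1=\eta_2-Z\eta_1.
\end{equation}
In particular, $L\psi=0$ for $S=S_\Phi$.

\begin{lemma}\label{L:deg}
If $\Phi\in\SD$ is degenerate, then $\T(S_\Phi)=\Phi$.
\end{lemma}

\begin{proof}
By (\ref{E:dU}), $2U_y\epsilon_1=-U(1-\sigma)Z\epsilon_1$ is orthogonal to $U\epsilon_1$. Likewise $2U_x\epsilon_2=-U(1+\sigma)Z\epsilon_2$ is orthogonal to $U\epsilon_2$. Together with (\ref{E:Ulim}), this shows that $U$ is the frame $(e_1,e_2)$ attached to $S_\Phi$ in Section \ref{S:eigen}.

Fix $r$, and take $f=\epsilon_2$ and $\omega_0=(0,h(r))^T$ in (\ref{E:dress}). Then $\psi=\epsilon_2-G^*\theta$ satisfies (\ref{E:chi}) with the bounded function $\chi=-\dot G^*\theta$. On the line $y=r$ we have $\omega_0=G\epsilon_2$, so $\psi=e_2$ there. As $x\to-\infty$ we have $\theta\to(h(r),0)^T$, so $\psi\to\epsilon_2$ and $\chi_2\to0$. By uniqueness, $\psi=\Psi(\cdot\,;r)$. Finally, as $y\to-\infty$ we have $\theta\to(h(r),A_1(x)h(r))^T$. Thus $\psi^1\to-g(x)^*h(r)=-\Phi(x,r)$.
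\end{proof}

\begin{proof}[Proof of Theorem \ref{T:IST}]
By Lemmas \ref{L:Phi}, \ref{L:recon} and \ref{L:SPhi}, $\SD$ is open, both maps are continuous, and $S_{\T(S)}=S$. The identity $\T(S_\Phi)=\Phi$ holds on a dense subset of $\SD$ by Lemma \ref{L:deg}, and hence on all of $\SD$.
\end{proof}

\section{The Cauchy problem I: Linearization of the flow}\label{S:cauchy}

\begin{lemma}\label{L:Lax}
Let $L,M$ be given by (\ref{E:Lax}), where $S$ takes values in $\mathbb S^2$ and $B$ is any matrix function. Then $[L,M]=C_2\partial_+^2+C_1\partial_+$ for some matrices $C_1,C_2$. Both vanish if and only if $B$ has the form (\ref{E:B}) and
\[
S_t=S\times\Delta S+vS_x+wS_y,\qquad v_y=\rho,\qquad w_x=-\rho.
\]
\end{lemma}

\begin{proof}
Expanding the commutator gives
\[
C_2=i(\partial_-S+S\dot S)+[S,B],\qquad
C_1=S_t+iS\ddot S-\partial_-B+S\dot B-B\dot S.
\]
The equation $C_2=0$ determines the part of $B$ that anticommutes with $S$, and is equivalent to (\ref{E:B}). Insert (\ref{E:B}) in $C_1$, and use the rule $[a,b]=2i\,a\times b$ for the matrices attached to vectors $a,b$. The result is
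\[
C_1=\left(S_t-S\times\Delta S-vS_x-wS_y\right)+(v_y-w_x-2\rho)+(v_y+w_x)S.
\]
The first bracket anticommutes with $S$, so $C_1=0$ exactly when all three brackets vanish.
\end{proof}

\begin{lemma}\label{L:evol}
If $S$ is a solution, then $\Phi(t)=\T(S(t))$ satisfies $\Phi_t=-i\Delta\Phi$.
\end{lemma}

\begin{proof}
Let $f(y,t)$ be a Schwartz solution of $f_t=if_{yy}$, and set
\[
\psi(x,y,t)=-\int_y^\infty\Psi(x,y;r)f_r(r,t)\,dr,
\]
where $\Psi$ is formed from $S(t)$. This is an eigenfunction, of class $C^1$ in $t$. It vanishes on the top edge and equals $f\epsilon_2$ on the left edge. On the bottom edge $\psi^1=F:=\int\Phi(x,r,t)f_r\,dr$.

By Lemma \ref{L:Lax}, $L(M\psi)=0$, and $M\psi$ has bounded spatial derivatives. It vanishes on the top edge. By (\ref{E:rad}) we have $B=0$ on the left and bottom edges, so on the left edge $M\psi=(f_t-if_{yy})\epsilon_2=0$. Uniqueness from the corner $(-\infty,+\infty)$ gives $M\psi=0$. On the bottom edge this says that $F_t+iF_{xx}=0$, that is,
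\[
\int\left(\Phi_t+i\Delta\Phi\right)(x,r,t)\,f_r(r,t)\,dr=0.
\]
At a given time $f$ is an arbitrary Schwartz function. So $\Phi_t+i\Delta\Phi$ is independent of $r$, and it vanishes because it decays.
\end{proof}

\begin{lemma}\label{L:converse}
If $\Phi(t)=e^{-it\Delta}\Phi_0$ lies in $\SD$ for $t$ in an open interval $I$, then $S_{\Phi(t)}$ is a solution on $I$.
\end{lemma}

\begin{proof}
On a compact subinterval, the hypothesis persists under small changes of $\Phi_0$. By Lemma \ref{L:SPhi}, the time-integrated equation passes to limits. So we may assume that $\Phi=g^*h$ is degenerate, with
\begin{equation}\label{E:gh}
g_t=ig'',\qquad h_t=-ih''.
\end{equation}
In (\ref{E:dress}), let $\omega_0$ be constant and let $f$ solve $f_t=-i\sigma\ddot f$. Then
\begin{equation}\label{E:Omt}
G_t=i\ddot G\sigma,\qquad
\Omega_t=i(\dot G\sigma\dot G^*-G\sigma\ddot G^*),\qquad
\omega_t=i(\dot G\sigma\dot f-G\sigma\ddot f).
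\end{equation}
Therefore $\theta_t=i\Omega^{-1}(\dot G\sigma\eta_1-G\sigma\eta_2)$. Together with (\ref{E:dpsi}) this gives
\[
\psi_t=-iU\sigma\eta_2-iW\sigma\eta_1,\qquad
\ddot\psi=U\eta_2+(\dot U-UZ)\eta_1.
\]
Eliminate $W$ by (\ref{E:dU}) and put $\Gamma=U^*\dot U$. We find that $L\psi=M\psi=0$ for $S=U\sigma U^*$ and
\[
B=iU\left(\Gamma\sigma+\sigma\Gamma+[Z,\sigma]\right)U^*.
\]

Given a point $(x,y,t)$, we can choose $\omega_0$ so that $\theta=0$ there. At that point $\eta_1=\dot f$ and $\eta_2=\ddot f$ are arbitrary, and hence so are $\dot\psi$ and $\ddot\psi$. Thus $C_1=C_2=0$ in Lemma \ref{L:Lax}. The functions $v,w$ are the diagonal entries of $U^*BU$, namely $v=2i\Gamma_{11}$ and $w=-2i\Gamma_{22}$. By (\ref{E:Ulim}), $v\to0$ as $y\to-\infty$ and $w\to0$ as $x\to-\infty$. Since $v_y=\rho=-w_x$, we conclude that $v=\phi_x$ and $w=-\phi_y$, with $\phi$ given by (\ref{E:rad}).
\end{proof}

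\begin{proof}[Proof of Theorem \ref{T:cauchy}]
By Theorem \ref{T:IST} and Lemma \ref{L:converse}, $S_{\Phi(t)}$ is a solution with data $S_0$ on the stated interval. Let $S$ be any solution with these data, on an interval $I\ni0$. Lemma \ref{L:evol} gives $\T(S(t))=\Phi(t)$. By Theorem \ref{T:IST}, $\Phi(t)\in\SD$ and $S(t)=S_{\Phi(t)}$ for all $t\in I$.
\end{proof}

\section{The Cauchy problem II: Generic global existence}\label{S:generic}

Let $k\ge2$. Let $g(x,t)\in\C^k$ be the solution of $g_t=ig''$ whose components at $t=0$ are the first $k$ Hermite functions, and let $h=\overline g$. These functions are real analytic in $(x,t)$. They vanish nowhere, since their first components are Gaussians. For a complex $k\times k$ matrix $C$, put
\[
\Phi_C(s,r,t)=g(s,t)^*\,C\,h(r,t).
\]
This solves $\Phi_t=-i\Delta\Phi$. We form $A_1,A_2$ from $g,h$ as in Section \ref{S:inv}. By (\ref{E:Omt}), $A_1(+\infty)$ and $A_2(+\infty)$ do not depend on $t$. They are not zero, because the derivative of the first Hermite function is a nonzero multiple of the second.

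\begin{lemma}\label{L:count}
For almost every $C$, the kernel $\Phi_C(\cdot,\cdot,t)$ has no singular point at any time, except possibly $(+\infty,+\infty)$. The regularity of that point does not depend on $t$.
\end{lemma}

\begin{proof}
A nonzero solution of (\ref{E:GL}) with $c=0$ has the form $\alpha=g^*\zeta_1$, $\beta=h^*\zeta_2$, where $\zeta=(\zeta_1,\zeta_2)\ne0$ and
\begin{equation}\label{E:lin}
CA_2(y)\zeta_2=-\zeta_1,\qquad C^*A_1(x)\zeta_1=\zeta_2.
\end{equation}
Conversely, every such $\zeta$ gives a nonzero solution. This proves the last assertion.

By (\ref{E:lin}), none of $\zeta_1$, $\zeta_2$, $A_1\zeta_1$, $A_2\zeta_2$ vanishes. So for fixed $(z,t,\zeta)$, the equations (\ref{E:lin}) prescribe one column and one row of $C$ in suitable bases. The set of such $C$ is empty or has real dimension $2k^2-(4k-2)$.

We now consider all $(z,t,[\zeta],C)$, with $[\zeta]\in\mathbb{CP}^{2k-1}$, that satisfy (\ref{E:lin}). There are two cases.

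\emph{(a) $z\in\R^2$.} By (\ref{E:null}), $g(x,t)^*\zeta_1=0$ and $h(y,t)^*\zeta_2=0$. So for fixed $(z,t)$, the point $[\zeta]$ lies in a projective space of real dimension $4k-6$. The total dimension is at most
\[
3+(4k-6)+2k^2-(4k-2)=2k^2-1.
\]

\emph{(b) $x\in\R$ and $y=+\infty$.} By (\ref{E:null}),
\[
g(x,t)^*\zeta_1=0,\qquad\zeta_1^*A_1(x)^*\zeta_1+\zeta_2^*A_2(+\infty)\zeta_2=0.
\]
The first condition defines a projective space of real dimension $4k-4$. The second does not hold identically on it, as one sees by taking $\zeta_1=0$. So the total dimension is at most
\[
2+(4k-5)+2k^2-(4k-2)=2k^2-1.
\]
The case $x=+\infty$, $y\in\R$ is symmetric.

In each case the set in question is real analytic. It is therefore a countable union of manifolds of dimension less than $2k^2$, and its projection to the space of matrices $C$ has measure zero. The points of the left and bottom edges are always regular.
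\end{proof}

\begin{proof}[Proof of Theorem \ref{T:generic}]
Let $\SD_n$ be the set of $\Phi_0$ such that $e^{-it\Delta}\Phi_0\in\SD$ for $|t|\le n$. It is open, since $\SD$ is open and the free flow is continuous on $\R\times\Sch$. By Theorem \ref{T:cauchy}, the data with a global solution form the set $\T^{-1}(\bigcap_n\SD_n)$. By Theorem \ref{T:IST}, it remains to show that $\bigcap_n\SD_n$ is dense in $\SD$.

Finite Hermite expansions are dense in $\Sch(\R^2)$. So a nonempty open subset of $\SD$ contains $\Phi_C(\cdot,\cdot,0)$ for some $k\ge2$ and all $C$ in a nonempty open set. For these $C$ the point $(+\infty,+\infty)$ is regular at $t=0$. By Lemma \ref{L:count}, almost all of them give elements of $\bigcap_n\SD_n$.
\end{proof}

\section{The Cauchy problem III: Self-similar blow-up}\label{S:blowup}

By (\ref{E:null}), a kernel of rank one can be singular only where both of its factors vanish. We therefore take odd factors.

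\begin{proof}[Proof of Theorem \ref{T:blowup}]
\emph{Step 1: The data.} Put
\[
\gamma(x,t)=\frac{x}{(1+4it)^{3/2}}\exp\Big(-\frac{x^2}{1+4it}\Big),\qquad
\kappa(t)=\frac t{\sqrt{1+16t^2}}.
\]
Then $\gamma_t=i\gamma_{xx}$ and $|\gamma_x(0,t)|^2=\kappa'(t)$. The function $\kappa'/\kappa=1/(t+16t^3)$ decreases strictly from $+\infty$ on $t>0$. So there is $T\in(0,\frac12)$ for which the positive numbers $\mu,\nu$ defined by
\[
\mu^2=\frac{\kappa'(T)}{\kappa(T)},\qquad\nu^2=\frac{\kappa'(1-T)}{\kappa(1-T)}
\]
satisfy $\mu/\nu=m$. Let $\lambda\in\C$ satisfy $|\lambda|^2\kappa(T)\kappa(1-T)=1$; its argument is chosen in Step 3. Set
\[
g=\lambda\gamma(x,t),\qquad h=\gamma(y,1-t),\qquad\Phi(s,r,t)=\overline{g(s,t)}\,h(r,t).
\]
Then (\ref{E:gh}) holds, so $\Phi_t=-i\Delta\Phi$.

\emph{Step 2: The singular points.} Here $k=1$, and $\tau:=\det\Omega=1+A_1A_2$. Since $g\,\overline{g'}$ and $h\,\overline{h'}$ are odd, $A_1(\pm\infty)=A_2(\pm\infty)=0$. So no point on the edges of $\Rb^2$ is singular. At a finite singular point, a null vector of $\Omega$ has both components nonzero. Then (\ref{E:null}) gives $g=h=0$, that is, $x=y=0$.

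By (\ref{E:Omt}), $\partial_tA_1=i|g_x|^2$ at $x=0$, and $A_1=\frac12|g|^2=0$ at $x=t=0$. The same reasoning applies to $A_2$, starting from $t=1$. Hence
\begin{equation}\label{E:A0}
A_1(0,t)=i|\lambda|^2\kappa(t),\qquad A_2(0,t)=i\kappa(1-t),
\end{equation}
and $\tau(0,0,t)=1-|\lambda|^2\kappa(t)\kappa(1-t)$. The product $\kappa(t)\kappa(1-t)$ is symmetric about $t=\frac12$ and nonpositive for $t\le0$. It is strictly increasing on $(0,\frac12)$, because $\kappa'/\kappa$ decreases. Thus $\Phi(t)\in\SD$ exactly when $t\notin\{T,1-T\}$. By Theorems \ref{T:IST} and \ref{T:cauchy}, the solution with data $S_0=S_{\Phi(0)}$ exists exactly on $(-\infty,T)$.

\emph{Step 3: The profile.} By (\ref{E:Ufin}) and the identity $A_1+\overline{A_1}=|g|^2$, the first column of $U_\Phi$ is $\tau^{-1}(1-\overline{A_1}A_2,\ g\overline h)^T$. It spans the $+1$ eigenspace of $S$, so
\begin{equation}\label{E:explicit}
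\frac{S_1+iS_2}{1+S_3}=\frac{g\overline h}{1-\overline{A_1}A_2}.
\end{equation}
Let $t=T-\delta$, $x=\sqrt\delta X$ and $y=\sqrt\delta Y$. Write $g_1=g_x(0,T)$, $h_1=h_y(0,T)$, $a=|\lambda|^2\kappa(T)$ and $b=\kappa(1-T)$. Then
\[
ab=1,\qquad b|g_1|^2=\mu^2,\qquad a|h_1|^2=\nu^2,\qquad|g_1h_1|=\mu\nu.
\]
By (\ref{E:A0}) and the oddness of $g$ and $h$,
\begin{align*}
A_1&=ia+\delta|g_1|^2\left(\tfrac12X^2-i\right)+O(\delta^2),\\
A_2&=ib+\delta|h_1|^2\left(\tfrac12Y^2+i\right)+O(\delta^2),
\end{align*}
with errors in $C^\infty_{loc}$. Consequently
\begin{align*}
1-\overline{A_1}A_2&=-\tfrac i2\delta\left(\mu^2X^2-\nu^2Y^2+2i(\mu^2-\nu^2)\right)+O(\delta^2),\\
g\overline h&=\delta\,g_1\overline{h_1}XY+O(\delta^2).
\end{align*}
Choose the argument of $\lambda$ so that $ig_1\overline{h_1}=\mu\nu$. Since $\mu\ne\nu$, the leading term of the denominator does not vanish. So (\ref{E:explicit}) converges to (\ref{E:profile}) in $C^\infty_{loc}$. As $\Sigma_m$ is not constant, the lower bound for $\|\nabla S(t)\|_{L^\infty}$ follows.

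\emph{Step 4: The energy.} As $R\to\infty$, $\Sigma_m(RX,RY)$ converges smoothly on the annulus $1\le X^2+Y^2\le4$ to the map with stereographic coordinate $2mXY/(m^2X^2-Y^2)$. This map is not constant. So all large dyadic annuli carry at least a fixed positive amount of the energy of $\Sigma_m$, and $\int|\nabla\Sigma_m|^2=\infty$. The energy is scale invariant, so Step 3 and Fatou's lemma give $\|\nabla S(t)\|_{L^2}\to\infty$ as $t\uparrow T$.
\end{proof}

We close by noting that formula (\ref{E:explicit}) continues this example beyond the blow-up time. By Step 2, it defines a smooth map on all of $\R^3$ except the two points $(0,0,T)$ and $(0,0,1-T)$. By Lemma \ref{L:converse}, it is again a solution in $\X$ on each of the intervals $(T,1-T)$ and $(1-T,\infty)$. By Theorem \ref{T:generic}, both singularities are removed by an arbitrarily small perturbation of $S_0$.

\begin{thebibliography}{99}

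\bibitem{DK} V. G. Dubrovsky and B. G. Konopelchenko, \emph{Coherent structures for the Ishimori equation. I. Localized solitons with stationary boundaries}, Physica D 48 (1991), 367--395.

\bibitem{FS} A. S. Fokas and L.-Y. Sung, \emph{On the solvability of the $N$-wave, Davey--Stewartson and Kadomtsev--Petviashvili equations}, Inverse Problems 8 (1992), 673--708.

\bibitem{HN} N. Hayashi and P. I. Naumkin, \emph{On the Davey--Stewartson and Ishimori systems}, Math. Phys. Anal. Geom. 2 (1999), 53--81.

\bibitem{HS} N. Hayashi and J.-C. Saut, \emph{Global existence of small solutions to the Davey--Stewartson and the Ishimori systems}, Differential Integral Equations 8 (1995), 1657--1675.

\bibitem{I} Y. Ishimori, \emph{Multi-vortex solutions of a two-dimensional nonlinear wave equation}, Progr. Theoret. Phys. 72 (1984), 33--37.

\bibitem{KN} C. E. Kenig and A. R. Nahmod, \emph{The Cauchy problem for the hyperbolic-elliptic Ishimori system and Schr\"odinger maps}, Nonlinearity 18 (2005), 1987--2009.

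\bibitem{KPV} C. E. Kenig, G. Ponce and L. Vega, \emph{On the initial value problem for the Ishimori system}, Ann. Henri Poincar\'e 1 (2000), 341--384.

\bibitem{KM} B. G. Konopelchenko and B. T. Matkarimov, \emph{Inverse spectral transform for the Ishimori equation. I. Initial value problem}, J. Math. Phys. 31 (1990), 2737--2746.

\bibitem{LM} Q. P. Liu and M. Ma\~nas, \emph{Vectorial Ribaucour transformations for the Lam\'e equations}, J. Phys. A 31 (1998), L193--L200.

\bibitem{MRR} F. Merle, P. Rapha\"el and I. Rodnianski, \emph{Blowup dynamics for smooth data equivariant solutions to the critical Schr\"odinger map problem}, Invent. Math. 193 (2013), 249--365.

\bibitem{N} L. P. Nizhnik, \emph{The Inverse Nonstationary Scattering Problem} (in Russian), Naukova Dumka, Kiev, 1973.

\bibitem{O} T. Ozawa, \emph{Exact blow-up solutions to the Cauchy problem for the Davey--Stewartson systems}, Proc. Roy. Soc. London Ser. A 436 (1992), 345--349.

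\bibitem{P} G. Perelman, \emph{Blow up dynamics for equivariant critical Schr\"odinger maps}, Comm. Math. Phys. 330 (2014), 69--105.

\bibitem{So} A. Soyeur, \emph{The Cauchy problem for the Ishimori equations}, J. Funct. Anal. 105 (1992), 233--255.

\bibitem{Su} L.-Y. Sung, \emph{The Cauchy problem for the Ishimori equation}, J. Funct. Anal. 139 (1996), 29--67.

\bibitem{Ta} I. A. Taimanov, \emph{Blowing up solutions of the modified Novikov--Veselov equation and minimal surfaces}, Theoret. and Math. Phys. 182 (2015), 173--181.

\bibitem{Z} V. E. Zakharov, \emph{Description of the $n$-orthogonal curvilinear coordinate systems and Hamiltonian integrable systems of hydrodynamic type. I. Integration of the Lam\'e equations}, Duke Math. J. 94 (1998), 103--139.

\end{thebibliography}

\end{document}
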